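\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\feq}{\overline{\mathbb F}_q}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\PP}{\mathcal P}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\rest}{\operatorname{Res}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title[Chowla's conjecture at polynomial values]
{The M\"obius function at polynomial values and Chowla's conjecture
over every finite field of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

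\begin{abstract}
For every fixed odd $q$, we prove Chowla's conjecture over $\fq[x]$ for all
separable quadratic polynomials, and for all separable polynomials of any
degree with coefficients in $\fq[x^p]$. No largeness of $q$ is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Chowla \cite{Chowla} conjectured that if $P\in\Z[y]$ is square-free and of
positive degree, then
\begin{equation}\label{chowla Z}
\sum_{m\le X}\mu(P(m))=o(X).
\end{equation}
For linear $P$ this is the Prime Number Theorem in progressions. When $P$ splits
into linear factors it concerns the autocorrelation of $\mu$. Two-point
correlations were treated by Tao \cite{Tao} with logarithmic averages, and in
the recent preprint \cite{OpenAI} with ordinary ones. For an irreducible
polynomial of higher degree, such as $y^2+1$, the conjecture is open. It
embodies the parity obstruction to finding prime values of $P$.

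Let $q$ be a power of an odd prime $p$, let $M_n$ be the set of monic
polynomials of degree $n$ in $\fq[x]$, and let $\mu$ be the M\"obius function of
$\fq[x]$. We call $P\in\fq[x][y]$ \emph{separable} if it has positive degree in
$y$ and no repeated root over $\fq(x)$. The analogue of \eqref{chowla Z} asserts
that for fixed $q$ and separable $P$,
\begin{equation}\label{chowla Fq}
\sum_{F\in M_n}\mu(P(F))=o(q^n),\qquad n\to\infty .
\end{equation}
Conrad, Conrad and Gross \cite{CCG} showed that this can fail for inseparable
irreducible $P$.

Most of what is known requires $q$ to be large. Carmon and Rudnick \cite{CR}
obtained cancellation for products of linear factors when $n$ is fixed and
$q\to\infty$; see \cite{Carmon} for even $q$ and \cite{Entin} for nonlinear
polynomials in that limit. Sawin and Shusterman proved \eqref{chowla Fq} with a
power saving, first for products of linear factors \cite{SS1} and then for
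all separable $P$ of degree $d$ \cite{SS2}, provided that $q>4e^2d^2p^2$. This
excludes $q=p$ and $q=p^2$, and for a given field it bounds the degree. Gou, Wang
and Xu \cite{GWX} recently treated prime pairs, by way of two-point M\"obius
correlations, for all odd $q>10^{200}$. For arbitrary $q$, Klurman, Mangerel and
Ter\"av\"ainen \cite{KMT} handled two linear factors with logarithmic
averaging. As far as we know, \eqref{chowla Fq} had not been established over a
prime field for any irreducible $P$ of degree $d\ge2$, nor over any one field in
unbounded degree. We show:

\begin{thm}\label{thm:special}
Let $q$ be any odd prime power. Let $P\in\fq[x][y]$ be separable, and assume one
of the following:
\begin{enumerate}
\item $P$ has degree at most $2$ in $y$;
\item the coefficients of $P$ lie in $\fq[x^p]$, for instance in $\fq$;
\item $P=c_1y^d+c_0$ with $c_0,c_1\in\fq[x]$.
\end{enumerate}
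Then for every $\delta>0$,
\[
\sum_{F\in M_n}\mu(P(F))\ll_{q,P,\delta}\frac{q^n}{n^{1-\delta}} .
\]
\end{thm}

Thus $\mu(F^2+1)$ and $\mu(F^2+x)$ have mean zero over $\FF_3[x]$, and so does
$\mu(F^{100}+x)$. By (2), if $P(x,y)$ is any separable polynomial, then
\eqref{chowla Fq} holds for $P(x^p,y)$.

The three cases have a common source. The derivation $'=d/dx$ extends uniquely
to the separable closure of $\fq(x)$. We call a separable $P$ \emph{horizontal}
if there are $a,b\in\fq[x]$, $a\ne0$, such that
\begin{equation}\label{horizontal}
(a\theta+b)'=0\qquad\text{for every root $\theta$ of $P$.}
\end{equation}
Linear polynomials are clearly horizontal. For $P=c_2y^2+c_1y+c_0$ of
discriminant $\Delta$, take $a=2c_2\Delta^{(p-1)/2}$ and
$b=c_1\Delta^{(p-1)/2}$, so that $(a\theta+b)^2=\Delta^p$. In case (2) take
$a=1$, $b=0$. In case (3) with $d\geq 2$, separability gives $p\nmid d$ and
$c_0\ne0$. Take $b=0$ and $a=c_1^ic_0^j$ with $di\equiv1$, $dj\equiv-1\pmod p$,
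so that $(a\theta)^d$ is a $p$-th power in $\fq[x]$. Theorem~\ref{thm:special} is
therefore contained in the next result.

\begin{thm}\label{thm:main}
Let $q$ be odd. Let $P_1,\dots,P_r\in\fq[x][y]$ have positive degree in $y$, and
assume that $P=P_1\cdots P_r$ is separable and horizontal. Let
$\epsilon_i\in\{1,2\}$, at least one of them equal to $1$. Then for every
$\delta>0$,
\begin{equation}\label{main bound}
\sum_{F\in M_n}\mu(P_1(F))^{\epsilon_1}\cdots\mu(P_r(F))^{\epsilon_r}
\ll \frac{q^n}{n^{1-\delta}},
\end{equation}
where the implied constant depends only on $q$, $\delta$ and the $P_i$.
\end{thm}

With $P_i=y+\alpha_i$ these are the correlation sums of \cite{CR}. The theorem
covers any two distinct shifts, and any number of distinct shifts in $\fq[x^p]$.
It also gives the Liouville form of the conjecture. Here $\lambda$ is completely
multiplicative, equal to $1$ on $\fq^\times$ and to $-1$ on irreducibles, and
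$\lambda(0)=0$.

\begin{cor}\label{cor:liouville}
If $q$ is odd and $P$ is separable and horizontal, then
$\sum_{F\in M_n}\lambda(P(F))=o(q^n)$.
\end{cor}

Square factors of $P$ do not affect $\lambda$, so this includes every
$P\in\fq[y]$ which is not a constant times a square. We do not obtain
\eqref{chowla Fq} for a general separable polynomial of degree $d\ge3$. Our
saving is also much weaker than the power saving of \cite{SS2}, where that
result applies.

As in \cite{CR}, the proof begins with Pellet's formula, which expresses $\mu$
through the discriminant. As in \cite{CCG,SS1,SS2}, we then group together
polynomials with the same derivative, here the derivative $W=(aF+b)'$. On each
group $\mu(P(F))$ is essentially a Jacobi symbol modulo $W$. This leaves
character sums of length about $q^{n/p}$ to moduli of size about $q^n$. Sawin
and Shusterman estimate such sums one at a time, which is where they need $q$ to
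be large.

We bound instead the number of sums that fail to cancel. Following Burgess
\cite{Burgess}, we take a high moment and complete the sum over the starting
point, but we also complete the sum over the modulus. The resulting sums run
over the affine plane, and Deligne's theorem gives square-root cancellation in
them. Roughly speaking, it follows that of the $q^{2k}$ pairs formed by a modulus
of degree $k$ and a starting point, at most about $q^k$ are bad. This narrowly
fails to suffice, because our own family has $q^n$ pairs with $k$ close to $n$.

The missing saving comes from the small prime factors of $W$. They can be
removed from the modulus by shifting only by their multiples, as in the
$q$-analogue of van der Corput's method \cite{GR}. By itself this gains nothing.
We shift by multiples of a random polynomial $Q$ with very many small prime
factors, so that a single moment serves for many sets of small factors at once.
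For a typical $W$ this gains a factor $\exp(c\log^2n)$.

\section{Reduction to counting exceptional polynomials}

Throughout, $\pi$ and $\varpi$ denote primes, that is, monic irreducibles of
$\fq[x]$. We write $|G|=q^{\deg G}$, and $\rad G$ for the product of the primes
dividing $G$. The symbol $\E$ denotes an average, and $\chi_k$ is the quadratic
character of $\FF_{q^k}$, with $\chi_k(0)=0$. We fix $a,b$ as in
\eqref{horizontal}. Implied constants may depend on $q,\delta,a,b$ and the $P_i$,
and $n$ is assumed to be large in terms of these data.

\subsection{Jacobi symbols}
Let $d$ be the degree and $c$ the leading coefficient of $P$ in $y$. Set
\[
f(F)=\prod_i\mu(P_i(F))^{\epsilon_i},\qquad \Phi=\prod_iP_i^{\epsilon_i},
\qquad N=a\,c\,\disc_yP .
\]
Then $N\ne0$, and if $N(\rho)\ne0$ then $P(\rho,y)$ is separable of degree $d$.
Put
\[
W(F)=(aF+b)',\qquad n_0=n+\deg a,\qquad h=\lfloor n/p\rfloor-\deg a ,
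\]
so that $\deg W(F)\le n_0$ for $F\in M_n$.

Taking the logarithmic derivative of
$P(F)=ca^{-d}\prod_\theta\big((aF+b)-(a\theta+b)\big)$ and using
\eqref{horizontal}, we find
\begin{equation}\label{derivative}
a\cdot\big(P(F)\big)'=\Big(\frac{ac'}{c}-da'\Big)P(F)+W(F)\,(\partial_yP)(F).
\end{equation}
The same identity holds for each $P_i$, with its own degree and leading
coefficient and with the same $W(F)$.

For a nonzero $S\in\fq[x]$ with $\deg S\le h$, let
\[
V_S=\{a^{p-1}v^p:\ v\in\fq[x],\ \deg v<h,\ S\mid v\},\qquad V=V_1 .
\]
This is an $\fq$-vector space of dimension $h-\deg S$. Every $t\in V_S$ satisfies
$\deg t<n$, $S^2\mid t$ and $(at)'=0$. In particular, translation by $V$
preserves $M_n$, and $W(F+t)=W(F)$ for $t\in V$.

For monic $U$ we write $\rest(U,G)=\prod_{U(\rho)=0}G(\rho)$, the roots being
counted with multiplicity. The Jacobi symbol is
$\leg GU=\chi_1(\rest(U,G))$. Pellet's formula (see \cite{CCG}) says that for
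monic $U$ of degree $m$,
\begin{equation}\label{pellet}
\mu(U)=(-1)^m\chi_1\big((-1)^{m(m-1)/2}\rest(U,U')\big).
\end{equation}
The next lemma is a variant of formulas in \cite{CCG,SS2}.

\begin{lem}\label{lem:jacobi}
Let $S$ be a nonzero multiple of $N$ with $\deg S\le h$. Let $F\in M_n$ with
$W=W(F)\ne0$, and let $W^*$ be the largest monic divisor of $W$ coprime to $S$.
Then there is $\kappa\in\{0,\pm1\}$, depending on $F$ and $S$, such that
\[
f(F+t)=\kappa\leg{\Phi(F+t)}{W^*}\qquad\text{for all }t\in V_S .
\]
\end{lem}

\begin{proof}
It suffices to prove the corresponding formula for $\mu(H_t)$, where
$H_t=P_i(F+t)$. We allow $t\in V_S\otimes\feq$. The degree of $H_t$ and its
leading coefficient $\nu$ do not depend on $t$, and $H_t\equiv H_0\pmod{S^2}$.
If $\pi^2\mid H_0$ for some $\pi\mid S$, we take $\kappa=0$.

Otherwise let $D$ be the monic greatest common divisor of $H_0$ and $S$, and
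write $H_t=\nu DU_t$. Then $U_t$ is monic of fixed degree and
$U_t\equiv U_0\pmod S$, so $U_t$ is coprime to $S$. For $t\in V_S$ we have
$\mu(H_t)=\mu(D)\mu(U_t)$. By \eqref{derivative}, at each root $\rho$ of $U_t$,
\[
\nu\,a(\rho)D(\rho)\,U_t'(\rho)=W(\rho)\,(\partial_yP_i)\big(\rho,F(\rho)+t(\rho)\big).
\]
Taking the product over $\rho$ gives
\[
\rest(U_t,\nu aD)\,\rest(U_t,U_t')
=\rest\Big(U_t,\frac{W}{W^*}\,(\partial_yP_i)(F+t)\Big)\rest(U_t,W^*).
\]

The first factor on each side is a polynomial function of $t$ on the affine
space $V_S\otimes\feq$. Neither has a zero. Indeed, a root $\rho$ of $U_t$ is not
a root of $S$, hence not a root of $aD$ or $W/W^*$, and $F(\rho)+t(\rho)$ is a
simple root of $P_i(\rho,y)$. Both factors are therefore constants in
$\fq^\times$. Finally,
\[
\rest(U_t,W^*)=\pm\rest(W^*,U_t)=\pm\frac{\rest(W^*,H_t)}{\rest(W^*,\nu D)},
\]
with a sign independent of $t$. The lemma now follows from \eqref{pellet}.
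\end{proof}

\subsection{Typical and exceptional polynomials}\label{sec:typical}
Fix $0<\delta<1/4$, and set
\[
\beta=\frac{\delta}{\log(1/\delta)},\qquad \gamma=\frac{\delta\beta}{16},\qquad
u=\gamma\log n,\qquad Y=\frac{n_0}{u}.
\]
Let $\PP$ be the set of primes with $n^\delta<\deg\pi\le n^{1-\delta}$. Note that
$n^{1-\delta}\le Y$. We call $F\in M_n$ \emph{typical} if $W=W(F)$ satisfies the
following conditions:
\begin{itemize}
\item[(T1)] $W\ne0$ and $\deg\rad W\ge3n/5$.
\item[(T2)] The product of the primes of degree at most $Y$ which divide $W$ has
degree at most $h/8$.
\item[(T3)] At least $\beta\log n$ primes of $\PP$ divide $W$.
\end{itemize}
We call $F$ \emph{exceptional} if $\big|\E_{t\in V}f(F+t)\big|\ge1/n$. We will
prove:

\begin{prop}\label{prop:exceptional}
The number of $F\in M_n$ which are both typical and exceptional is
$O(q^nn^{2-4u})$.
\end{prop}

\begin{prop}\label{prop:atypical}
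The number of $F\in M_n$ which are not typical is $O(q^nn^{-1+4\delta})$.
\end{prop}

Since $|f|\le1$ and $u\to\infty$, these give
\[
\Big|\sum_{F\in M_n}f(F)\Big|\le\sum_{F\in M_n}\Big|\E_{t\in V}f(F+t)\Big|
\ll q^n\big(n^{-1}+n^{2-4u}+n^{-1+4\delta}\big)\ll q^nn^{-1+4\delta}.
\]
As $\delta$ can be taken arbitrarily small, Theorem~\ref{thm:main} follows.

\section{Cancellation in the complete sums}

\subsection{A character sum over the plane}
Applying Weil's bound on each vertical line would give $O(q^{3k/2})$ for the sum
below. We need $q^k$. This holds once the family of curves $z^2=R(\xi,y)$ has a
totally degenerate member.

\begin{prop}\label{prop:plane}
Let $K$ be a finite Galois extension of $\fq(x)$, and let $g\ge0$, $\Delta\geq1$.
Let $R\in\fq[x,y]$ have degree $2g+2$ in $y$ and degree at most $\Delta$ in $x$.
Assume that
\begin{enumerate}
\item $R$ has $2g+2$ distinct roots in $K$;
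\item for some prime $\varpi$ we have $R\equiv\Psi^2\pmod\varpi$, where
$\Psi\in(\fq[x]/\varpi)[y]$ has degree $g+1$ and no repeated root.
\end{enumerate}
Then for all $k\ge1$,
\[
\sum_{\xi,\eta\in\FF_{q^k}}\chi_k(R(\xi,\eta))\ll_{K,g}\Delta\,q^k .
\]
\end{prop}

\begin{proof}
Let $X$ be the open subset of the $x$-line on which the leading coefficient and
the discriminant of $R$ do not vanish. Its complement in $\mathbb P^1$ has
$O_g(\Delta)$ geometric points. Over $X$, the equation $z^2=R(x,y)$ defines a
family of smooth projective curves of genus $g$. Let $\mathcal F$ be its first
cohomology sheaf with coefficients in $\Q_2$, which is lisse of rank $2g$ and
pure of weight $1$. For $\xi\in X(\FF_{q^k})$, the sum over $\eta$ is
$-\tr(\Frob_\xi\mid\mathcal F)+O(1)$. It therefore suffices to bound the sum of
these traces, and we may assume $g\ge1$.

Write $\overline X=X\otimes\feq$. We have $H^0_c(\overline X,\mathcal F)=0$, and
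by Deligne \cite[Th\'eor\`eme 3.3.1]{Deligne} the Frobenius eigenvalues on
$H^1_c(\overline X,\mathcal F)$ have absolute value at most $q$. By the trace
formula, it remains to show that
\begin{equation}\label{cohomology}
H^2_c(\overline X,\mathcal F)=0,\qquad
\dim H^1_c(\overline X,\mathcal F)\ll_{K,g}\Delta .
\end{equation}

Let $J$ be the Jacobian of the generic fiber. Its rational $2$-adic Tate module
$T$ is the dual of $\mathcal F$. By Poincar\'e duality, the first assertion says
that the space $T_0\subset T$ of invariants of the geometric fundamental group
is zero. The Galois group of $\fq(x)$ acts on $T_0$ through that of $\fq$.
Suppose that $\alpha$ is an eigenvalue of the arithmetic Frobenius of $\fq$ on
$T_0$. Specializing at a closed point of $X$ gives $|\alpha|=q^{1/2}$, by Weil's
theorem.

On the other hand, by (2) the curve reduces modulo $\varpi$ to the two rational
curves $z=\pm\Psi(y)$, which cross transversally at the $g+1$ roots of $\Psi$.
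Hence $J$ has semistable reduction at $\varpi$, and the identity component of the
special fiber of its N\'eron model is a torus \cite[\S\S7.4, 9.2, 9.4]{BLR}. The
inertia invariants of $T$ at $\varpi$ form the rational Tate module of this torus
\cite[Lemma 2]{ST}. On it, every eigenvalue of the Frobenius at $\varpi$ is
$|\varpi|$ times a root of unity. As $T_0$ lies in these invariants, we get
$|\alpha|=q$. This contradiction shows that $T_0=0$.

The Grothendieck--Ogg--Shafarevich formula \cite[Chapter 2]{Katz} now gives
\[
\dim H^1_c(\overline X,\mathcal F)
=2g\big(\#(\mathbb P^1\setminus X)(\feq)-2\big)
+\sum_{v\in\mathbb P^1(\feq)}\operatorname{Swan}_v(\mathcal F).
\]
By (1), the $2$-torsion of $J$ is rational over $K$, so the Galois group of $K$
acts on $T$ through a pro-$2$ group. The ramification groups of positive upper
index are pro-$p$ groups, and $p$ is odd. Hence any such group which acts
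trivially on $K$ acts trivially on $T$. Thus $\operatorname{Swan}_v(\mathcal F)$
is at most $2g$ times the largest upper break of $K/\fq(x)$ at $v$. The sum of
the Swan conductors is therefore $O_{K,g}(1)$, which proves \eqref{cohomology}.
\end{proof}

\subsection{Biased configurations}
A \emph{type} is a finite sequence $(k_1,e_1),\dots,(k_m,e_m)$ of pairs of
positive integers. We call $m$ its length and $\sum k_ie_i$ its degree. A
\emph{configuration} $Z$ of this type is a sequence of points
$(\xi_i,\eta_i)\in\FF_{q^{k_i}}^2$, $1\le i\le m$, the $i$-th point being given
the multiplicity $e_i$. The points need not be distinct, and need not generate
$\FF_{q^{k_i}}$. For $t\in V$, set
\[
\phi_Z(t)=\prod_{i=1}^m\chi_{k_i}\big(\Phi(\xi_i,\eta_i+t(\xi_i))\big)^{e_i}.
\]
We say that $Z$ is \emph{$S$-biased} if
\begin{equation}\label{biased}
\E_{s\in V}\Big(\E_{t\in V_S}\phi_Z(s+t)\Big)^2\ge n^{-2}.
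\end{equation}

Set $\ell=3p$, and fix a prime $\varpi$ of degree
$\lceil(2\ell+1)\log n\rceil$. Then $\varpi\nmid N$ and
$|\varpi|\ge n^{2\ell+1}$.

\begin{prop}\label{prop:biased}
There is a constant $C\ge1$, depending only on $q$ and the $P_i$, with the
following property. Let $S$ be a nonzero multiple of $\varpi$ with
$\deg S\le h/2$. Then the number of $S$-biased configurations of a given type,
of length $m$ and degree $k\le n_0$, is at most $4n^{2\ell}(Cn)^mq^k$.
\end{prop}

\begin{proof}
Call $\mathbf s=(s_1,\dots,s_\ell)\in V^\ell$ \emph{separated} if
$\prod_jP(y+s_j)$ has no repeated root modulo $\varpi$. A random element of $V$
is uniformly distributed modulo $\varpi$, because $\varpi\nmid a$,
$h\ge\deg\varpi$, and the $p$-th power map is bijective modulo $\varpi$. If
$\mathbf s$ is not separated, then some $s_i-s_j$ with $i\ne j$ is congruent to a
difference of two roots of $P\bmod\varpi$. The proportion of such $\mathbf s$ is
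at most $\ell^2d^2/|\varpi|\le\frac12n^{-2\ell}$.

Raising \eqref{biased} to the power $\ell$, we find that every $S$-biased $Z$
satisfies
\[
\E_{\mathbf s\in V^\ell}\mathbf 1_{\mathbf s\text{ separated}}\,
\prod_{j=1}^\ell\Big(\E_{t\in V_S}\phi_Z(s_j+t)\Big)^2\ge\tfrac12n^{-2\ell}.
\]
By positivity, it is enough to prove that for each separated $\mathbf s$,
\begin{equation}\label{moment}
\sum_Z\prod_{j=1}^\ell\Big(\E_{t\in V_S}\phi_Z(s_j+t)\Big)^2\le2(Cn)^mq^k,
\end{equation}
where $Z$ runs over all configurations of the given type.

Expanding the squares, the left side of \eqref{moment} is the average over
$t_1,\tilde t_1,\dots,t_\ell,\tilde t_\ell\in V_S$ of
\begin{equation}\label{product}
\prod_{i=1}^m\ \sum_{\xi,\eta\in\FF_{q^{k_i}}}\chi_{k_i}(R(\xi,\eta))^{e_i},
\qquad R=\prod_{j=1}^\ell\Phi(y+s_j+t_j)\,\Phi(y+s_j+\tilde t_j).
\end{equation}
The tuples with $t_j=\tilde t_j$ for all $j$ have proportion
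$(\#V_S)^{-\ell}\le q^{-\ell h/2}\le q^{-n_0}$. For them we bound
\eqref{product} by $q^{2k}$, so they contribute at most $q^k$.

Now suppose that $I=\{j:t_j\ne\tilde t_j\}$ is nonempty. We claim that the
$i$-th sum in \eqref{product} has absolute value at most $Cnq^{k_ie_i}$, which
will give \eqref{moment}. For $e_i\ge2$ this is trivial, so let $e_i=1$. Let
$P^\circ$ be the product of those of $P_1,\dots,P_r$ which occur in $\Phi$ with
exponent $1$. Then $R$ is a square times
\[
R_0=\prod_{j\in I}P^\circ(y+s_j+t_j)\,P^\circ(y+s_j+\tilde t_j).
\]
Since $R$ is nonzero of total degree $O(n)$, it has $O(nq^{k_i})$ zeros over
$\FF_{q^{k_i}}$. We may therefore replace $R$ by $R_0$.

We check the hypotheses of Proposition~\ref{prop:plane} for $R_0$, taking for $K$
the splitting field of $P$. Its degree in $y$ is even, positive and at most
$2\ell d$, and its degree in $x$ is $O(n)$. Since $\varpi$ divides all the $t_j$
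and $\tilde t_j$, we have $R_0\equiv\Psi^2\pmod\varpi$ with
$\Psi=\prod_{j\in I}P^\circ(y+s_j)$. The reduction of $\Psi$ has full degree as
$\varpi\nmid N$, and has no repeated root as $\mathbf s$ is separated. This is (2).

The roots of $R_0$ are $\theta-s_j-t_j$ and $\theta-s_j-\tilde t_j$, where
$j\in I$ and $P^\circ(\theta)=0$. They lie in $K$. Roots belonging to different
pairs $(\theta,j)$ are distinct even modulo a place above $\varpi$, and the two
roots belonging to the same pair differ by $t_j-\tilde t_j\ne0$. This is (1).
Proposition~\ref{prop:plane} now gives the claim.
\end{proof}

\section{Counting the exceptional polynomials}

In this section we prove Proposition~\ref{prop:exceptional}. For a typical $F$,
write the monic associate of $W(F)$ as $W_0W_1W_2$, where
\begin{itemize}
\item $W_2$ is the product of the prime factors of degree greater than $Y$, with
their multiplicities;
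\item $W_1$ is the product of the distinct prime factors lying in $\PP$;
\item $W_0$ is the remaining monic factor.
\end{itemize}
By (T1) and (T2), and since $h\le n/3$,
\begin{equation}\label{sizes}
\deg\rad(W_0W_1)\le\frac h8,\qquad
\deg\rad W_2\ge\frac{3n}5-\frac n{24}>\frac{n_0}2 .
\end{equation}
Let $\mathcal E(W_0,j)$ be the set of typical exceptional $F$ with a given $W_0$
and with $\deg W_1=j$. We fix $W_0$ and $j$ for which this set is nonempty.

\subsection{A fixed set of small primes}

\begin{lem}\label{lem:fixedQ}
Let $Q$ be a product of distinct primes of $\PP$ with $\deg Q\le h/4$. Then
\[
\#\{F\in\mathcal E(W_0,j):W_1\mid Q\}\le n^{4u}\,\frac{q^{n_0-j}}{|W_0|}.
\]
\end{lem}

\begin{proof}
Take $S=N\varpi Q\rad W_0$. Then $\deg S\le3h/8+O(\log n)\le h/2$, and all the
prime factors of $S$ have degree at most $Y$. Let $F$ be in the set to be
counted. Every prime factor of $W_0W_1$ divides $S$, so the largest monic
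divisor of $W(F)$ coprime to $S$ is $W_2$.

Write $W_2=\pi_1^{e_1}\cdots\pi_m^{e_m}$ with distinct $\pi_i$ of degrees $k_i$,
and choose a root $\xi_i\in\FF_{q^{k_i}}$ of each $\pi_i$. Let $Z(F)$ be the
configuration formed by the points $(\xi_i,F(\xi_i))$ with multiplicities $e_i$.
Its length is $m\le n_0/Y=u$, and its degree is $\deg W_2\le n_0-\deg W_0-j$.

We first show that $Z(F)$ is $S$-biased. For $s\in V$ we have $W(F+s)=W(F)$.
Lemma~\ref{lem:jacobi}, applied to $F+s$, gives $\kappa_s\in\{0,\pm1\}$ with
\[
f(F+s+t)=\kappa_s\leg{\Phi(F+s+t)}{W_2}=\kappa_s\,\phi_{Z(F)}(s+t),
\qquad t\in V_S .
\]
Hence, by the Cauchy--Schwarz inequality and since $F$ is exceptional,
\[
\E_{s\in V}\Big(\E_{t\in V_S}\phi_{Z(F)}(s+t)\Big)^2
\ge\Big(\E_{s\in V}\E_{t\in V_S}f(F+s+t)\Big)^2
=\Big(\E_{t\in V}f(F+t)\Big)^2\ge n^{-2}.
\]

Next, $Z(F)$ determines $F$. Suppose that $Z(F)=Z(\tilde F)$, and put
$G=a(F-\tilde F)$. Both $G$ and $G'=W(F)-W(\tilde F)$ vanish at every $\xi_i$, so
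$(\rad W_2)^2$ divides $G$. Since $\deg G<n_0$, \eqref{sizes} forces $G=0$.

There are at most $(n_0+1)^{2u}$ types of length at most $u$ and degree at most
$n_0$. By Proposition~\ref{prop:biased}, the number of $F$ is therefore at most
\[
(n_0+1)^{2u}\cdot4n^{2\ell}(Cn)^u\,q^{n_0-\deg W_0-j}.
\]
Since $u\to\infty$ with $n$, the factor in front of the power of $q$ is at most
$n^{4u}$ for large $n$.
\end{proof}

\subsection{A random set of small primes}
Set $L=n^{\delta/2}$. Form a random product $Q$ by including each $\pi\in\PP$
independently with probability $L/|\pi|$, which is less than $1$. Let
$F\in\mathcal E(W_0,j)$. By (T3), the probability that $W_1\mid Q$ is at least
\[
\frac{L^{\beta\log n}}{|W_1|}=n^{8u}q^{-j}.
\]
There are at most $q^k/k$ primes of degree $k$. Conditionally on $W_1\mid Q$, the
expected degree of $Q/W_1$ is therefore at most
\[
L\sum_{\pi\in\PP}\frac{\deg\pi}{|\pi|}\le Ln^{1-\delta}\le\frac h{16}.
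\]
Also $\deg W_1\le h/8$ by \eqref{sizes}. By Markov's inequality, the probability
that both $W_1\mid Q$ and $\deg Q\le h/4$ is at least $\frac12n^{8u}q^{-j}$.

Summing this over $F$ and comparing with Lemma~\ref{lem:fixedQ}, we obtain
\[
\tfrac12n^{8u}q^{-j}\,\#\mathcal E(W_0,j)\le n^{4u}\,\frac{q^{n_0-j}}{|W_0|},
\]
that is, $\#\mathcal E(W_0,j)\le2n^{-4u}q^{n_0}/|W_0|$. There are at most $n_0+1$
values of $j$, and the sum of $1/|W_0|$ over monic $W_0$ of degree at most $n_0$
is $n_0+1$. Hence the number of typical exceptional $F$ is at most
$2(n_0+1)^2n^{-4u}q^{n_0}$. This proves Proposition~\ref{prop:exceptional}.
\qed

\section{Counting the atypical polynomials}

We now prove Proposition~\ref{prop:atypical}. Probabilities refer to a uniformly
random $F\in M_n$, and $W=W(F)$. We use two facts about the distribution of $W$.

First, if $W(F)=W(\tilde F)$ then $a(F-\tilde F)$ is an element of $\fq[x^p]$ of
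degree less than $n_0$. So each value of $W$ is taken $O(q^{n/3})$ times.

Second, if $D$ is square-free, coprime to $a$, and of degree at most $n/2$, then
\begin{equation}\label{level}
\operatorname{Prob}(D\mid W)=1/|D| .
\end{equation}
Indeed, $aF+b$ is uniformly distributed modulo $D^2$. Differentiation induces a
linear map $\fq[x]/D^2\to\fq[x]/D$, and this map is onto because
$(DG)'\equiv D'G\pmod D$ and $D'$ is invertible modulo $D$.

\subsection{The radical}
Let $\sigma=1/30$. The number of monic polynomials of degree at most $n_0$ with a
given radical $D$ is at most
\[
\sum_{\substack{G\text{ monic}\\ \rad G=D}}\Big(\frac{q^{n_0}}{|G|}\Big)^\sigma
=q^{\sigma n_0}\prod_{\pi\mid D}\frac1{|\pi|^\sigma-1}\ll q^{n/30},
\]
since only finitely many primes give a factor greater than $1$. Summing over $D$
of degree less than $3n/5$, and adding $W=0$, we find that $O(q^{19n/30})$ values
of $W$ violate (T1). Thus (T1) fails with probability $O(q^{-n/30})$.

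\subsection{The smooth part}
If (T2) fails, then $W$ has a monic square-free divisor $D$, coprime to $a$ and
composed of primes of degree at most $Y$, with $h/9<\deg D\le h/9+Y\le n/2$. By
\eqref{level}, for any $A>0$ this has probability at most
\[
e^{-Ah/(9Y)}\prod_{\deg\pi\le Y}\Big(1+\frac{e^{A\deg\pi/Y}}{|\pi|}\Big)
\le e^{-Ah/(9Y)}\exp\Big(\sum_{k\le Y}\frac{e^{Ak/Y}}k\Big)
\ll_A n\,e^{-Ah/(9Y)} .
\]
In the last step we used $e^{Ak/Y}\le1+e^Ak/Y$ for $k\le Y$. We have
$h/Y\ge(\gamma/2p)\log n$. Taking $A=36p/\gamma$, we see that (T2) fails with
probability $O(1/n)$.

\subsection{The number of small prime factors}
Let $\omega$ be the number of primes of $\PP$ dividing $W$, so that
\[
\delta^\omega=\prod_{\pi\in\PP}\big(1-(1-\delta)\mathbf 1_{\pi\mid W}\big).
\]
By the Prime Polynomial Theorem,
$\Lambda:=\sum_{\pi\in\PP}1/|\pi|=(1-2\delta)\log n+O(1)$. Let $J$ be the largest
even integer not exceeding $n^\delta/2$. Then \eqref{level} applies to any
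product of at most $J$ distinct primes of $\PP$.

For numbers $w_\pi\in[0,1]$, truncating the expansion of $\prod(1-w_\pi)$ at an
even order gives an upper bound, and at an odd order a lower bound. We apply this
at order $J$ to $\delta^\omega$ and take expectations. We then apply it at order
$J+1$ to the numbers $(1-\delta)/|\pi|$. The result is
\[
\E\delta^\omega\le\prod_{\pi\in\PP}\Big(1-\frac{1-\delta}{|\pi|}\Big)
+\frac{\Lambda^{J+1}}{(J+1)!}\ll n^{-(1-\delta)(1-2\delta)}\le n^{-1+3\delta}.
\]
Since $\delta^{-\beta\log n}=n^\delta$, the probability that $\omega<\beta\log n$
is $O(n^{-1+4\delta})$. This proves Proposition~\ref{prop:atypical}, and with it
Theorem~\ref{thm:main}. \qed

\section{The Liouville function}

It remains to prove Corollary~\ref{cor:liouville}. Fix an integer $T>\deg N$. We
first show that
\begin{equation}\label{tail}
\#\{F\in M_n:\ \pi^2\mid P(F)\text{ for some $\pi$ with }\deg\pi>T\}
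\ll q^n\big(q^{-T}+n^{-1}\big),
\end{equation}
with a constant independent of $T$. We may discard the $O(q^{n/3})$ polynomials
with $W(F)=0$. If $\pi\nmid N$ and $\pi^2\mid P(F)$, then $\pi\mid W(F)$ by
\eqref{derivative}, and so $\deg\pi\le n_0$. By Hensel's lemma, $F$ lies in one
of at most $d$ classes modulo $\pi^2$, which together contain at most
$d(q^n/|\pi|^2+1)$ elements of $M_n$. Summing over $T<\deg\pi\le n_0$ gives
\eqref{tail}.

Let $B$ be the product of all primes of degree at most $T$, and fix $e\ge1$.
Write $F=F_1+B^eG$, with $\deg F_1<e\deg B$ and $G\in M_{n-e\deg B}$. Let
$\tau_e$ be the proportion of $F_1$ for which $\pi^e\mid P(F_1)$ for some
$\pi\mid B$. Since $P$ has finitely many roots in the $\pi$-adic completion of
$\fq[x]$ for each $\pi$, we have $\tau_e\to0$ as $e\to\infty$.

For each of the remaining $F_1$, let $D=\gcd(P(F_1),B^e)$ and
\[
\tilde P(y)=P(F_1+B^ey)/D\in\fq[x][y].
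\]
This polynomial is separable and horizontal, and its values are coprime to $B$.
Unless $F$ is counted in \eqref{tail}, the value $\tilde P(G)$ is therefore
square-free, and $\lambda(P(F))=\lambda(D)\mu(\tilde P(G))$. Applying
Theorem~\ref{thm:main} to each of the finitely many $\tilde P$, we obtain
\[
\limsup_{n\to\infty}\ q^{-n}\Big|\sum_{F\in M_n}\lambda(P(F))\Big|
\ll\tau_e+q^{-T}.
\]
Letting $e\to\infty$ and then $T\to\infty$ proves the corollary. \qed

\end{document}
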